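\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\lct}{\mathrm{lct}}
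\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\LC}{\mathrm{LC}}
\newcommand{\hvol}{\widehat{\rm vol}}
\numberwithin{equation}{section}

\title{Stable degenerations of log canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the stable degeneration theorem from Kawamata log terminal (klt) singularities to all log canonical (lc) singularities. Measuring the normalized volume along the minimal lc center, we construct a canonical minimizing filtration. We prove that its associated graded ring is finitely generated and defines a K-semistable semi-log canonical cone. For a klt singularity, this filtration is the minimizer of Chi Li's normalized volume.
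\end{abstract}

\maketitle

\section{Introduction}

A klt singularity $x\in (X,\Delta)$ of dimension $n$ has a preferred degeneration to a cone. It is selected by the normalized volume $\hvol(v)=A_{X,\Delta}(v)^n\cdot\vol(v)$ of \cite{Li18}. This function has a minimizer \cite{Blu18}, which is quasi-monomial \cite{Xu20} and unique up to rescaling \cite{XZ21}. Xu and Zhuang \cite{XZ25} proved that its associated graded ring is finitely generated, and the spectrum of that ring is a K-semistable log Fano cone \cite{LX18,LX20}. The theorem has since been extended to families \cite{Che24} and to log Fano fibration germs \cite{HMQWZ}, and the degeneration is known to preserve non-degenerate forms \cite{XZ26}. All these works concern klt singularities.

The purpose of this paper is to treat lc singularities. By inversion of adjunction, they are the only normal singularities that can have a $\bQ$-Gorenstein degeneration to a semi-log canonical (slc) cone. The klt statement cannot be kept verbatim, because the infimum of $\hvol$ at a non-klt point is zero. If $x$ is not an lc center, there is no minimizer. If it is, then every lc place centered at $x$ is a minimizer, and such valuations need not be finitely generated (see the beginning of \cite[Section 3]{XZ25}).

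\subsection{Main theorem}
Let $x\in (X=\Spec(R),\Delta)$ be an lc singularity over $\bC$. Let $W$ be the minimal lc center through $x$, with $W=X$ in the klt case, and let $d=\dim W$. For a filtration $\cF$ of $R$ by $\fm_x$-primary ideals, we set
\begin{equation}\label{e-nu}
\nu(\cF):=\lct(X,\Delta;\cF)^d\cdot \mult(\cF|_W),\qquad \nu(x,X,\Delta):=\inf_\cF\nu(\cF).
\end{equation}
For klt singularities $\nu(x,X,\Delta)$ is the local volume \cite{Liu18}. For a plt pair with $\bQ$-Cartier reduced boundary, it is, up to a dimensional constant, the rate at which the local volume vanishes as the coefficient of $W$ tends to one (see \cite[Section 6]{LLX20}).

A valuation $u\in\Val_{W,x}$ is viewed as a filtration of $R$ with value $+\infty$ on the ideal of $W$. When $d=0$, we let $\Val_{W,x}$ consist of the trivial valuation.

\begin{thm}[Higher rank finite generation for lc singularities]\label{t-fg}
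Let $x\in (X=\Spec(R),\Delta)$ be an lc singularity. Up to rescaling, exactly one $u\in\Val_{W,x}$ satisfies $\nu(u)=\nu(x,X,\Delta)$. Put $A(u):=\lct(X,\Delta;u)$, and for $c>0$ and $f\in R$ define
\begin{equation}\label{e-uc}
u_c(f):=\inf\big\{w(f)\mid w\in\Val_{X,x},\ w\ge\min\{u,c\}\text{ on }R,\ A_{X,\Delta}(w)\le A(u)\big\}.
\end{equation}
Then for all $c\gg0$ the algebra $\gr_{u_c}R$ is finitely generated and, apart from its grading, independent of $c$.
\end{thm}

If $(X,\Delta)$ is klt, then $u$ is the minimizer of $\hvol$ and $u_c=u$ for $c\gg 0$, so the statement becomes \cite[Theorem 1.1]{XZ25}. That theorem is an input to our proof. In general $u_c$ is the minimum of finitely many quasi-monomial valuations.

The formula \eqref{e-nu} also makes sense for slc singularities. We call an slc cone \emph{K-semistable} if its grading minimizes $\nu$. A degeneration of $x\in(X,\Delta)$ (Definition \ref{d-multi}) is called \emph{stable} if its central fiber is a K-semistable slc cone whose minimal lc center again has dimension $d$. For $d=n$ this means that the central fiber is a K-semistable log Fano cone in the usual sense \cite[Theorem 2.34]{LX18}. For $d=0$ it means that the central fiber is an orbifold cone over an slc log Calabi--Yau pair.

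\begin{thm}[Stable degeneration of lc singularities]\label{t-sd}
Let $x\in(X,\Delta)$ be an lc singularity and let $c\gg0$.
\begin{enumerate}
\item The filtration $u_c$ minimizes $\nu$ and induces a stable degeneration to a cone $(X_0=\Spec(\gr_{u_c}R),\Delta_0;\xi_c)$. The pair $(X_0,\Delta_0)$ does not depend on $c$, its minimal lc center is $\Spec(\gr_u\cO_{W,x})$, and $\nu(x_0,X_0,\Delta_0)=\nu(x,X,\Delta)$.
\item Conversely, the filtration of any stable degeneration minimizes $\nu$ and restricts on $W$ to a multiple of $u$.
\item The central fiber of any stable degeneration and $(X_0,\Delta_0)$ degenerate equivariantly to a common cone, which is again a stable degeneration of $x\in(X,\Delta)$.
\end{enumerate}
\end{thm}

The first two parts extend \cite[Theorem 1.2(1)--(2)]{XZ25}. The third part of that theorem, the K-polystable degeneration of \cite{LWX21}, does not extend: Example \ref{x-toric} is an lc surface singularity each of whose stable degenerations can be degenerated further. Part (3) above is the uniqueness statement that replaces it. We also obtain the lc version of \cite[Theorem 1.3]{XZ25}.

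\begin{cor}\label{c-alg}
For any lc singularity, $\nu(x,X,\Delta)$ is a positive algebraic number.
\end{cor}

\subsection{Finite generation via polyhedra of lc places}
The proof has two parts. The first takes place on $W$. Adjunction equips $W$ with a boundary and a moduli part, and the latter is b-semiample by \cite{BFMT}. We replace it by an average of general divisors, as is done for twisted K-stability in \cite[Theorem 1.8]{LXZ22}. A priori this could lower the volume. However, if the divisors are generic, they are permuted by automorphisms of $\bC$, so the unique minimizer has the same value on each of them. When there are more than $d$ of them, that value must be zero. This gives the following statement.

\begin{thm}\label{t-center}
If $d>0$, there is a klt pair $(W,\Theta)$ such that $\hvol(x,W,\Theta)=\nu(x,X,\Delta)$, and whose normalized volume is minimized by $u$.
\end{thm}

The second part lifts the degeneration from $W$ to $X$. We use multiple degenerations over $\bA^r$, an idea due to \cite{Xu21,XZ25}; see also \cite{ABB,Liu26} for log Calabi--Yau pairs. In \cite{XZ25} the central fiber is proved to be irreducible, and this identifies it with the associated graded ring of the minimizer. Here the central fiber can be reducible (Example \ref{x-cusp}), so a different identification is needed. The valuations in \eqref{e-uc} form finitely many polyhedra in a dual complex, and their vertices move linearly when $(u,c)$ is perturbed. Rational perturbations, together with the direction $c=\infty$, yield a multiple degeneration. Concavity bounds its filtration from above by $u_c$. The opposite bound holds because each component of the central fiber produces a valuation that competes in \eqref{e-uc}.

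As in \cite{XZ25}, the singularity $X$ itself is normal. We do not construct stable degenerations of non-normal slc singularities.

\section{Preliminaries}

We work over $\bC$ with the terminology of \cite{KM98,Kol13}. In a singularity $x\in(X=\Spec(R),\Delta)$, the ring $(R,\fm)$ is the local ring of a normal variety at a closed point, and $\Delta$ is an effective $\bQ$-divisor with $K_X+\Delta$ $\bQ$-Cartier. Results about varieties are applied after spreading out. Divisorial valuations may be rescaled by any positive real number. For an lc pair, $\LC(X,\Delta)$ is the set of valuations of log discrepancy zero, including the trivial one. On any log resolution it is a finite union of simplicial cones of monomial valuations.

The \emph{rational envelope} of $\beta\in\bR^q$ is the smallest rational subspace containing it. Two rational linear forms that agree at $\beta$ agree on its rational envelope.

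\subsection{Filtrations}
A \emph{filtration} is a function $\cF\colon R\to[0,+\infty]$, positive exactly on $\fm$, with $\cF(0)=+\infty$, $\cF(f+g)\ge\min\{\cF(f),\cF(g)\}$ and $\cF(fg)\ge\cF(f)+\cF(g)$. We write
\[
\cF^\lambda=\{f\mid \cF(f)\ge\lambda\},\qquad \gr_\cF R=\bigoplus_\lambda\cF^\lambda/\cF^{>\lambda},\qquad \lct(\cF)=\lim_{\lambda\to\infty}\lambda\cdot\lct(\cF^\lambda).
\]
If $W\subseteq X$ has ideal $I$ and dimension $d$, then $\cF|_W$ is given by the images of the $\cF^\lambda$, and
\[
\mult(\cF|_W)=\lim_{\lambda\to\infty}\frac{d!}{\lambda^d}\dim_\bC R/(\cF^\lambda+I).
\]
In \eqref{e-nu} we set $\nu(\cF)=1$ if $d=0$, and $\nu(\cF)=+\infty$ if $\lct(\cF)=+\infty$. The filtration \emph{generated by $z_0,\dots,z_q$ with weights $\beta_0,\dots,\beta_q$} is the one whose $\lambda$-th ideal is generated by the monomials of weight at least $\lambda$.

\subsection{Klt singularities}
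We need the following parts of the klt theory.

\begin{thm}\label{t-klt}
Let $x\in(W,\Theta)$ be a klt singularity of dimension $d>0$.
\begin{enumerate}
\item \cite[Theorems 1.1--1.3]{XZ25}, \cite{LX18}. The function $\hvol$ has a minimizer $u$, unique up to rescaling. It is quasi-monomial and $\gr_u\cO_{W,x}$ is finitely generated. The induced degeneration $x_0\in(W_0,\Theta_0)$ is klt, and $\hvol(x_0,W_0,\Theta_0)=\hvol(x,W,\Theta)$ is a positive algebraic number.
\item \cite{JM12,Blu18}. If $\lct(\cF)<+\infty$, there is $v\in\Val_{W,x}$ with $v\ge\cF$ and $A_{W,\Theta}(v)=\lct(\cF)$. In particular
$\lct(\cF)^d\cdot\mult(\cF)\ge\hvol(v)\ge\hvol(x,W,\Theta)$.
\item \cite[Section 2]{LX20}. If $v\ge v'$ in $\Val_{W,x}$ and $\vol(v)=\vol(v')>0$, then $v=v'$.
\end{enumerate}
\end{thm}

\begin{lem}\label{l-perturb}
Keep the notation of Theorem \ref{t-klt}.
\begin{enumerate}
\item Let $z_0,\dots,z_q$ be nonzero elements of the maximal ideal whose initial forms generate $\gr_u\cO_{W,x}$. Let $\beta=(u(z_j))_j$ and let $V$ be its rational envelope. For $\beta'\in V$ close to $\beta$, the filtration generated by the $z_j$ with weights $\beta'$ is a valuation $u^{\beta'}$ with $u^{\beta'}(z_j)=\beta'_j$, and $u^\beta=u$. These valuations degenerate $(W,\Theta)$ to $(W_0,\Theta_0)$, with the same initial forms of the $z_j$. On a suitable log resolution, which may be taken to dominate any given one, they lie in the interior of one simplicial cone and depend on $\beta'$ by a rational linear map. In particular $a(\beta'):=A_{W,\Theta}(u^{\beta'})$ extends to a rational linear form on $V$.
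\item There are an integer $\ell>0$ and a nonzero $\bar g\in \gr_u\cO_{W,x}$ of degree $\ell A_{W,\Theta}(u)$ such that $(W,\Theta+\frac1\ell\dv(g))$ is lc whenever $g$ has initial form $\bar g$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a log resolution on which $u$ is monomial with $\bQ$-linearly independent weights. Near $u$ in the corresponding cone, the map $v\mapsto(v(z_j))_j$ is rational linear. It is a local isomorphism onto $V$, since the $\beta_j$ generate the value group of $u$. Now (1) is \cite[Lemma 2.10]{LX18}, in the form used in the proof of \cite[Lemma 4.3]{XZ25}.

Part (2) is clear if $d=1$. In general, by \cite[Lemma 3.2]{XZ25}, $u$ is an lc place of some lc pair $(W,\Theta+\frac1\ell\dv(g_1))$. Let $\bar g$ be the initial form of $g_1$, and apply (1) to a list containing $g_1$ and $g$. For rational $\beta'$, the valuation $u^{\beta'}$ is an lc place of the same pair, and it comes from a Koll\'ar component because its central fiber is klt. By \cite[Lemma 2.17]{XZ25}, the pair $(W_0,\Theta_0+\frac1\ell\dv(\bar g))$ is lc. Inversion of adjunction \cite{Kaw07} on the Rees family of $u^{\beta'}$ gives the claim for $g$.
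\end{proof}

\subsection{Lc centers}\label{ss-centers}
We count the irreducible components of an slc pair among its lc centers. An intersection of lc centers is a union of lc centers, a union of lc centers is seminormal, and the minimal lc center through a point is normal \cite{Amb03,Fuj14}. Seminormality implies that the scheme-theoretic intersection of two unions of lc centers is reduced.

Let $(Z,\Delta_Z)$ be an lc pair, let $(Y,\Delta_Y)$ be its crepant pullback to a log resolution or a dlt modification, and let $S$ be a stratum of the coefficient one part of $\Delta_Y$. Adjunction gives a sub-pair $(S,\Delta_S)$, whose log discrepancy function we denote by $A_S$. It is determined by a Poincar\'e residue at the generic point of $S$, so it is unchanged by modifications of $Y$ that are isomorphisms at this point. The next lemma is a form of the inversion of adjunction in \cite{Hac14,FH23}.

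\begin{lem}\label{l-ia}
Let $z$ be a point in the image of $S$, and let $\Gamma\ge0$ be a $\bQ$-Cartier $\bQ$-divisor on $Z$ not containing that image. Assume $A_S(w)\ge w(\Gamma)$ for every divisorial valuation $w$ of $S$ whose center on $Z$ contains $z$. Then $(Z,\Delta_Z+\Gamma)$ is lc at $z$.
\end{lem}

\begin{proof}
Suppose $\gamma:=\lct_z(Z,\Delta_Z;\Gamma)<1$, and localize at $z$. The minimal lc center of $(Z,\Delta_Z+\gamma\Gamma)$ then lies in the support of $\Gamma$. This pair has a log resolution which agrees with $Y$ at the generic point of $S$. The minimal model program that turns it into a dlt modification is an isomorphism outside the exceptional divisors of positive log discrepancy, hence at the generic point of $S$. By \cite[Theorem 4.40]{Kol13}, the birational transform of $S$ contains a stratum mapping onto the minimal lc center. It is a proper subvariety, as $\Gamma$ does not contain the image of $S$. Thus there is a divisorial valuation $w$ of $S$ with $A_S(w)=\gamma\cdot w(\Gamma)$ and $w(\Gamma)>0$, a contradiction.
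\end{proof}

\subsection{Cones}
An \emph{slc cone} $(X_0,\Delta_0;\xi)$ consists of an affine slc pair with a $\bG_m^r$-action, such that $\cO(X_0)$ is $\bN^r$-graded with degree zero part $\bC$, and a vector $\xi\in\bR^r_{>0}$. The $\xi$-grading defines a filtration $\wt_\xi$ at the vertex $x_0$. For divisible $\ell$, the sheaf $\cO(\ell(K_{X_0}+\Delta_0))$ has a homogeneous generator, and we write $\ell A(\xi)$ for its $\xi$-weight. Then
\begin{equation}\label{e-cone}
\lct(X_0,\Delta_0;\wt_\xi)=A(\xi).
\end{equation}
Indeed, by continuity we may take $\xi$ integral. On each component of the normalization, $\wt_\xi$ is then a divisorial valuation of log discrepancy $A(\xi)$, and the weighted blowup is lc when the exceptional divisor is given coefficient one (cf. \cite[Section 3.1]{Kol13}).

We say that the cone is \emph{K-semistable} if $\nu(\wt_\xi)=\nu(x_0,X_0,\Delta_0)$.

\section{Minimizers on the minimal lc center}\label{s-center}

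From now on $x\in(X,\Delta)$ is lc, $W$ is its minimal lc center, and $I\subseteq R$ is the ideal of $W$. In this section we assume $d>0$ and prove a more precise version of Theorem \ref{t-center}.

\subsection{Adjunction}
On a dlt modification of $(X,\Delta)$, fix a stratum $S$ which is minimal among those mapping onto $W$. If $W=X$, take $S=X$. Since no lc center is smaller than $W$, the pair $(S,\Delta_S)$ is klt. Moreover $K_S+\Delta_S\sim_\bQ0$.

\begin{lem}\label{l-cbf}
There are a projective birational morphism $W'\to W$ and a log smooth sub-klt pair $(W',B')$ with the following properties.
\begin{enumerate}
\item $-(K_{W'}+B')$ is semiample, and the pushforward of $B'$ to $W$ is effective.
\item For every divisorial valuation $v$ of $W$,
\[
A_{W',B'}(v)=\min\{A_S(w)\mid w\text{ divisorial on }S,\ w|_{\bC(W)}=v\}.
\]
\item If $w$ is a divisorial valuation of $S\times\bA^1$ and $\bar w$ is its restriction to $W\times\bA^1$, then $A_{(S,\Delta_S)\times\bA^1}(w)\ge A_{(W',B')\times\bA^1}(\bar w)$.
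\end{enumerate}
\end{lem}

\begin{proof}
Let $S\to\widetilde W\to W$ be the Stein factorization. We apply the canonical bundle formula to the klt-trivial fibration $S\to\widetilde W$; see \cite{Amb04} and \cite[Sections 8.3--8.4]{Kol07}. By definition, the discriminant b-divisor has coefficient $1-\widetilde A(P)$ along a divisor $P$ over $\widetilde W$, where $\widetilde A(P)$ is the minimum of $A_S$ over the divisorial extensions of $\ord_P$. Let $\widetilde W'$ be a model over which the fibration satisfies the standard normal crossing assumptions, and let $\widetilde B'$ be the discriminant on it. The moduli b-divisor descends to $\widetilde W'$, which means that $\widetilde A=A_{\widetilde W',\widetilde B'}$. The normal crossing assumptions are preserved by taking the product with $\bA^1$, so the same holds for $S\times\bA^1$ and $(\widetilde W',\widetilde B')\times\bA^1$.

By \cite{BFMT}, the moduli b-divisor of a klt-trivial fibration with effective boundary is b-semiample. Hence $-(K_{\widetilde W'}+\widetilde B')$ is semiample.

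By \cite[Theorem 4.45]{Kol13}, the cover $\widetilde W\to W$ is Galois, and each element of its group $G$ lifts to a crepant birational self-map of $(S,\Delta_S)$. Thus $\widetilde A$ is $G$-invariant. After passing to a higher model, $G$ acts on $(\widetilde W',\widetilde B')$. Let $(W',B')$ be a log resolution of the quotient, with the crepant boundary. Semiampleness descends along finite surjections of normal varieties. Log discrepancies are preserved by restriction along crepant finite maps (see the proof of \cite[Proposition 5.20]{KM98}). This proves everything except effectivity. For that, let $P\subseteq W$ be a prime divisor. It is dominated by a prime divisor of $S$, and $\Delta_S\ge0$, so (2) gives $A_{W',B'}(P)\le1$.
\end{proof}

We write $A_W:=A_{W',B'}$. Valuations of $W$ can be approached from $X$ without changing the log discrepancy.

\begin{lem}\label{l-approx}
Let $v\in\Val_{W,x}$ be divisorial. There are $w_p\in\Val_{X,x}$ $(p\ge 1)$ such that $A_{X,\Delta}(w_p)=A_W(v)$, $w_p(I)\ge p$, and for each $f\in R\setminus I$ we have $w_p(f)=v(f)$ when $p\gg0$.
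\end{lem}

\begin{proof}
Let $w$ attain the minimum in Lemma \ref{l-cbf}(2). Choose a log resolution $Y$ of $(X,\Delta)$, unchanged at the generic point of $S$, such that $w=e\cdot\ord_C$ for a component $C$ of $F\cap S_Y$. Here $S_Y$ is the birational transform of $S$, and $F$ is a component of the simple normal crossing divisor. By adjunction $A_S(C)=A_{X,\Delta}(F)$. The components containing $S_Y$ have log discrepancy zero. Let $w_p$ be the monomial valuation at the generic point of $C$ with weight $p$ on each of them and weight $e$ on $F$. It has the stated properties.
\end{proof}

\subsection{A generic boundary}

\begin{thm}\label{t-theta}
There is a klt pair $(W,\Theta)$, with normalized volume minimizer $u$, such that:
\begin{enumerate}
\item The crepant pullback of $\Theta$ to $W'$ is $B'+D$, where $D\ge0$ does not contain the center of $u$.
\item If $\Gamma\ge0$ is $\bQ$-Cartier on $X$, does not contain $W$, and $(W,\Theta+\Gamma|_W)$ is lc, then $(X,\Delta+\Gamma)$ is lc.
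\item $\nu(x,X,\Delta)=\nu(u)=\hvol(x,W,\Theta)$ and $A(u)=A_{W,\Theta}(u)$.
\item If $\cF$ minimizes $\nu$ and $\cF|_W$ is a valuation, then after rescaling $\cF$ we have $\cF|_W=u$ and $\lct(X,\Delta;\cF)=A(u)$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $e>0$ and sections $s_0,\dots,s_p$ generating $\cO_{W'}(-e(K_{W'}+B'))$. The data $x\in W$, $(W',B')$ and the $s_j$ are defined over a countable algebraically closed field $k_0\subseteq\bC$. Fix $N>d$ and complex numbers $c_{ij}$ $(1\le i\le N,\ 0\le j\le p)$ that are algebraically independent over $k_0$. Put
\[
D_i=\Big(\sum_jc_{ij}s_j=0\Big),\qquad D=\frac1{Ne}\sum_{i=1}^ND_i.
\]
By Bertini's theorem, the $D_i$ and the components of $B'$ form a simple normal crossing divisor. As $K_{W'}+B'+D\sim_\bQ0$, the sub-klt pair $(W',B'+D)$ is the crepant pullback of a klt pair $(W,\Theta)$. Let $u$ be its minimizer.

Each permutation of the index $i$ extends to an automorphism of $\bC$ over $k_0$. This acts on the schemes $W$ and $W'$, fixes $x$ and $\Theta$, and permutes the $D_i$ accordingly. It preserves log discrepancies and lengths, so it fixes $u$ by uniqueness of the minimizer. Hence $u(D_1)=\dots=u(D_N)$. At most $d$ of the $D_i$ pass through any point of $W'$, so these numbers vanish. This proves (1).

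In the situation of (2), let $w$ be a divisorial valuation of $S$. Its restriction $v$ to $W$ is divisorial or trivial, and
$A_S(w)\ge A_W(v)\ge A_{W,\Theta}(v)\ge w(\Gamma)$. So Lemma \ref{l-ia} applies.

Applying (2) to products of general elements of an $\fm$-primary ideal $\fa$ gives the first inequality in
\[
\lct(W,\Theta;\fa\cO_W)\le\lct(X,\Delta;\fa)\le\frac{A_W(v)}{v(\fa)}.
\]
The second holds for divisorial $v\in \Val_{W,x}$ by Lemma \ref{l-approx}, and then for $v=u$ by continuity. Since $A_W(u)=A_{W,\Theta}(u)$ by (1), it gives $A(u)\le A_{W,\Theta}(u)$, so that $\nu(u)\le\hvol(x,W,\Theta)$. On the other hand, for any $\cF$ with $\nu(\cF)<+\infty$, Theorem \ref{t-klt}(2) provides $v\ge\cF|_W$ with
\[
\nu(\cF)\ge\lct(W,\Theta;\cF|_W)^d\cdot\mult(\cF|_W)\ge A_{W,\Theta}(v)^d\cdot\vol(v)\ge\hvol(x,W,\Theta).
\]
This proves (3). If $\cF$ is a minimizer, equality holds throughout. After rescaling we get $v=u$, $\lct(X,\Delta;\cF)=A(u)$ and $\mult(\cF|_W)=\vol(u)$. Now (4) follows from Theorem \ref{t-klt}(3).
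\end{proof}

We fix $\Theta$ and $u$ for the rest of the paper. By (1), the valuations of Lemma \ref{l-perturb} satisfy
\begin{equation}\label{e-AW}
A_W(u^{\beta'})=A_{W,\Theta}(u^{\beta'})=a(\beta').
\end{equation}
When $d=0$, the valuation $u$ is trivial and $A(u)=0$.

\section{Multiple degenerations and finite generation}

In this section we realize $u_c$ by a family over $\bA^r$. We first describe such families and decide when they are stable. We then construct them from lc places.

\subsection{Multiple degenerations}

\begin{defn}\label{d-multi}
A \emph{multiple degeneration} of $x\in(X,\Delta)$ is a scheme $\cX=\Spec(\cR)$, where
\[
R[t_1,\dots,t_r]\subseteq\cR=\bigoplus_{m\in\bZ^r}R_mt^{-m}\subseteq R[t_1^{\pm1},\dots,t_r^{\pm1}]
\]
is a normal, finitely generated, graded $R$-algebra, such that $\sum_iR_{e_i}=\fm$ and $(\cX,\Delta_\cX+H)$ is lc. Here $e_1,\dots,e_r$ is the standard basis, $\Delta_\cX$ is the closure of $\Delta\times\bG_m^r$, $H_i=\dv(t_i)$ and $H=\sum H_i$.

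A \emph{degeneration} is such an $\cX$ together with a vector $\xi\in\bR^r_{>0}$. Its filtration $\cF_\xi$ is given by $\cF_\xi^\lambda=\sum_{\langle m,\xi\rangle\ge\lambda}R_m$.
\end{defn}

The components of $H_i$ restrict to a finite set $\Sigma_i$ of $\bZ$-valued valuations of $X$. By normality,
\begin{equation}\label{e-Rm}
R_m=\{f\in R\mid w(f)\ge m_i\text{ for all }i\text{ and all }w\in\Sigma_i\}.
\end{equation}
So the fiber $X_0$ over $0\in\bA^r$ is $\bN^r$-graded with degree zero part $\bC$. Its vertex $x_0$ lies in every nonempty closed invariant subset of $\cX$.

By \cite[Theorem 4.54]{Kol23}, the lc condition says that $(\cX,\Delta_\cX)\to\bA^r$ is locally stable. In particular it is flat, and $(X_0,\Delta_0;\xi)$ is an slc cone. Local stability is preserved by base change. Thus vectors $\xi_1,\dots,\xi_{r'}\in\bZ^r_{>0}$ define, by pullback along the monomial map $\bA^{r'}\to\bA^r$, a multiple degeneration with the same central fiber. Its filtrations are the $\cF_\xi$ for positive combinations $\xi$ of the $\xi_j$.

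\begin{lem}\label{l-multi}
Let $(\cX,\xi)$ be a degeneration, and let $\cW\subseteq\cX$ be the closure of $W\times\bG_m^r$.
\begin{enumerate}
\item For some $\alpha\in\bQ^r$, the pair $(\cX,\Delta_\cX+H)$ is the crepant pullback of $(X\times\bA^r,\Delta\times\bA^r+\sum(1+\alpha_i)\dv(t_i))$. We have $A_{X,\Delta}=\alpha_i$ on $\Sigma_i$, and $A(\xi)=\langle\alpha,\xi\rangle$.
\item $\gr_{\cF_\xi}R\cong\cO(X_0)$, and $\cF_\xi$ is the minimum of finitely many quasi-monomial valuations $w_\eta\in\Val_{X,x}$ with $A_{X,\Delta}(w_\eta)=A(\xi)$. In particular $\lct(X,\Delta;\cF_\xi)\le A(\xi)$.
\item The scheme $\cW\cap X_0$ is a reduced union of $d$-dimensional lc centers of $(X_0,\Delta_0)$. Its ring is the associated graded ring of $\cF_\xi|_W$.
\item The pair $(X_0,\Delta_0)$ depends only on $\cF_\xi$. For an $\fm$-primary ideal $\fa$ with initial ideal $\ini_\xi(\fa)$, we have $\lct(X_0,\Delta_0;\ini_\xi(\fa))\le\lct(X,\Delta;\fa)$.
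\end{enumerate}
\end{lem}

\begin{proof}
(1) The difference between $K_\cX+\Delta_\cX+H$ and the pullback of $K_{X\times\bA^r}+\Delta\times\bA^r+\sum\dv(t_i)$ is $\bQ$-Cartier and supported on $H$. By the graded Nakayama lemma, a multiple of it is defined by a homogeneous unit of $R[t^{\pm1}]$. So it equals $\sum\alpha_iH_i$. If $\omega$ generates $\cO_X(\ell(K_X+\Delta))$ for divisible $\ell$, then $t^{-\ell\alpha}\omega$ restricts to a generator on $X_0$. This gives $A(\xi)=\langle\alpha,\xi\rangle$.

A torus invariant quasi-monomial valuation $\tilde w$ of $X\times\bA^r$ is a Gauss extension of its restriction $w$ to $X$. Its log discrepancy with respect to $\Delta\times\bA^r+\sum\dv(t_i)$ is therefore $A_{X,\Delta}(w)$. If $\tilde w$ is an lc place of $(\cX,\Delta_\cX+H)$, we obtain
\begin{equation}\label{e-gauss}
A_{X,\Delta}(w)=\sum\alpha_i\,\tilde w(t_i).
\end{equation}
This applies in particular to the components of $H_i$.

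(2) The fiber $X_0$ is reduced of pure codimension $r$. So $t_1,\dots,t_r$ is a regular system of parameters of $\cO_{\cX,\eta}$ at each generic point $\eta$ of $X_0$. Let $w_\eta$ be the restriction to $X$ of the monomial valuation at $\eta$ with weights $\xi$. Then $w_\eta\ge\cF_\xi$, and $A_{X,\Delta}(w_\eta)=A(\xi)$ by \eqref{e-gauss}. By definition of $\cF_\xi$, there is a surjection
\[
\cO(X_0)=\bigoplus_{m\in\bN^r}R_m\Big/\sum_iR_{m+e_i}\longrightarrow\gr_{\cF_\xi}R.
\]
Let $f=\sum_{\langle m,\xi\rangle=\lambda}f_m$, where the $f_m\in R_m$ represent a nonzero element of $\cO(X_0)$. For some $\eta$, one of the coefficients in $f=\sum(f_mt^{-m})\,t^m$ is a unit of $\cO_{\cX,\eta}$. Then $w_\eta(f)=\lambda$, so $f\notin\cF_\xi^{>\lambda}$. Hence the map is injective and $\cF_\xi=\min_\eta w_\eta$.

(3) By induction on $i$ and Section \ref{ss-centers}, the scheme $\cW\cap H_1\cap\dots\cap H_i$ is a reduced union of lc centers of $(\cX,\Delta_\cX+H_1+\dots+H_i)$. None of them lies in $H_{i+1}$, because the pair stays lc after adding $H_{i+1}$. Thus $\cW\cap X_0$ is reduced of pure dimension $d$. Its components are lc centers of $(X_0,\Delta_0)$ by inversion of adjunction. The argument of (2), applied to $\cW$, identifies its ring.

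(4) Fix finitely many elements of $R$. If $\xi'$ is integral, lies in the rational envelope of $\xi$, and has direction close to $\xi$, then these elements have the same initial forms for $\cF_{\xi'}$ as for $\cF_\xi$. So for any ideal $J$ we can arrange $\ini_\xi(J)\subseteq\ini_{\xi'}(J)$. The latter ideal defines the flat limit of $V(J)$ in the base change of $\cX$ to $\bA^1$ along $\xi'$. For $J=\fa$, inversion of adjunction on this family gives the inequality.

Now let $J$ be the ideal of a component of $\Delta$. The corresponding component of $\Delta_\cX$ cuts out on $X_0$ an ideal $J_0\subseteq\ini_\xi(J)$. This component is a relative Cartier divisor at the generic points of $\Delta_0$, since $X_0$ is smooth there. Hence $J_0$, $\ini_\xi(J)$ and $\ini_{\xi'}(J)$ agree in codimension one. So $\Delta_0$ is determined by the initial ideals for $\cF_\xi$.
\end{proof}

\subsection{A criterion for stability}
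Recall that $(\cX,\xi)$ is stable if $(X_0,\Delta_0;\xi)$ is K-semistable and its minimal lc center has dimension $d$. This can be read off from the restriction to $W$ and the number $A(\xi)$.

\begin{prop}\label{p-crit}
A degeneration $(\cX,\xi)$ is stable if and only if, after rescaling $\xi$,
\begin{equation}\label{e-crit}
\cF_\xi|_W=u\qquad\text{and}\qquad A(\xi)=A(u).
\end{equation}
In this case $\cF_\xi$ minimizes $\nu$, the minimal lc center of $(X_0,\Delta_0)$ is $W_0=\Spec(\gr_u\cO_{W,x})$, and $\nu(x_0,X_0,\Delta_0)=\nu(x,X,\Delta)$.
\end{prop}

\begin{proof}
If $d=0$, then $x_0$ is an lc center by Lemma \ref{l-multi}(3), and $A(\xi)=0$ by \eqref{e-cone}. So all the statements hold for every degeneration. Assume $d>0$.

Suppose $(\cX,\xi)$ is stable. By Lemma \ref{l-multi}(3), $\cW\cap X_0$ is the minimal lc center. It is integral, so $\cF_\xi|_W$ is a valuation. The initial ideals of the ideals $\{u\ge\lambda\}\subseteq R$ form a filtration on $X_0$. They contain the ideal of $\cW\cap X_0$, and taking initial ideals preserves colength. So Lemma \ref{l-multi}(4) gives the first inequality in
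\[
\nu(x,X,\Delta)=\nu(u)\ge\nu(x_0,X_0,\Delta_0)=A(\xi)^d\cdot\mult(\cF_\xi|_W)\ge\nu(\cF_\xi)\ge\nu(x,X,\Delta).
\]
The middle equality is K-semistability together with \eqref{e-cone}, and the next inequality is Lemma \ref{l-multi}(2). Thus $\cF_\xi$ is a minimizer, $\lct(X,\Delta;\cF_\xi)=A(\xi)$, and the two local invariants agree. Theorem \ref{t-theta}(4) yields \eqref{e-crit}.

Conversely, assume \eqref{e-crit}. Then $\cW\cap X_0=W_0$ is an lc center. Lift homogeneous generators of $\cO(W_0)$ to elements $z_j\in R_{m_j}$, so that $\beta_j=u(z_j)=\langle m_j,\xi\rangle$. Take a rational $\xi'$ close to $\xi$ in its rational envelope, and put $\beta'_j=\langle m_j,\xi'\rangle$. By Lemma \ref{l-multi}(3), $\cF_{\xi'}|_W$ is generated by the $z_j$ with weights $\beta'$, so it equals $u^{\beta'}$. Moreover $A(\xi')=a(\beta')$, because both sides are rational linear in $\xi'$ and agree at $\xi$.

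Clear the denominators of $\xi'$ and replace $\cX$ by its base change to $\bA^1$ along $\xi'$. Now $\cW$ is the Rees family of $u^{\beta'}$, with klt central fiber $(W_0,\Theta_0)$. Put $\alpha=A(\xi')=a(\beta')$. The pairs $(\cX,\Delta_\cX+X_0)$ and $(\cW,\Theta_\cW+W_0)$ are the crepant pullbacks of $(X,\Delta)\times\bA^1$ and $(W,\Theta)\times\bA^1$, each with $(1+\alpha)\dv(t)$ added to the boundary.

Let $g\in\cO(X_0)$ be nonzero on $W_0$ and let $\gamma\in\bQ_{>0}$. We claim:
\begin{equation}\label{e-claim}
(W_0,\Theta_0+\gamma\,\dv(g))\text{ is lc at }x_0\ \Longrightarrow\ (X_0,\Delta_0+\gamma\,\dv(g))\text{ is slc at }x_0.
\end{equation}
Lift $g$ to $\cX$ and put $\Gamma=\gamma\,\dv(g)$. By \cite{Kaw07}, $(\cW,\Theta_\cW+W_0+\Gamma|_\cW)$ is lc at $x_0$. On a suitable log resolution of $(\cX,\Delta_\cX+X_0)$, the birational transform of $S\times\bG_m$ is a stratum $\cS$ with image $\cW$. Let $w$ be a divisorial valuation of $\cS$ whose center on $\cX$ contains $x_0$, and let $\bar w$ be its restriction to $\cW$. By Lemma \ref{l-cbf}(3) and Theorem \ref{t-theta}(1),
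\begin{align*}
A_\cS(w)&=A_{(S,\Delta_S)\times\bA^1}(w)-(1+\alpha)w(t)\\
&\ge A_{(W,\Theta)\times\bA^1}(\bar w)-(1+\alpha)\bar w(t)=A_{\cW,\Theta_\cW+W_0}(\bar w)\ge w(\Gamma).
\end{align*}
By Lemma \ref{l-ia}, $(\cX,\Delta_\cX+X_0+\Gamma)$ is lc at $x_0$. Adjunction gives \eqref{e-claim}.

If some lc center were strictly contained in $W_0$, we could take $g$ vanishing on it and $\gamma$ small, contradicting \eqref{e-claim}. So $W_0$ is the minimal lc center. Applied to products of general elements, \eqref{e-claim} also gives $\lct(X_0,\Delta_0;\fa)\ge\lct(W_0,\Theta_0;\fa\cO_{W_0})$ for every $\fm_{x_0}$-primary ideal $\fa$. By Theorem \ref{t-klt} and \eqref{e-cone},
\[
\nu(x_0,X_0,\Delta_0)\ge\hvol(x_0,W_0,\Theta_0)=A(u)^d\cdot\vol(u)=\nu(\wt_\xi).
\]
Hence $(X_0,\Delta_0;\xi)$ is K-semistable.
\end{proof}

\subsection{Degenerations induced by lc places}
For klt singularities and sets $\Sigma_i$ with one element, the following construction is that of \cite{Xu21}.

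\begin{prop}\label{p-rees}
Let $\Gamma\ge0$ be a $\bQ$-Cartier $\bQ$-divisor such that $(X,\Delta+\Gamma)$ is lc. Let $\Sigma_1,\dots,\Sigma_r\subseteq\LC(X,\Delta+\Gamma)$ be nonempty finite sets of $\bZ$-valued valuations. Assume that $\Sigma_1\subseteq\Val_{X,x}$ and that $A_{X,\Delta}$ takes a constant value $\alpha_i$ on $\Sigma_i$. Then \eqref{e-Rm} defines a multiple degeneration, with $A(\xi)=\langle\alpha,\xi\rangle$.
\end{prop}

\begin{proof}
Let $\tau=t_1\cdots t_r$. For $w\in\Sigma_i$, the formula $\sum f_mt^m\mapsto\min_m\{w(f_m)+m_i\}$ defines a prime divisor $G_{i,w}$ over $X\times\bA^r$. It is an lc place of
\[
(X\times\bA^r,(\Delta+\Gamma)\times\bA^r+\dv(\tau)).
\]
Let $(\cY,B)$ be a $\bQ$-factorial dlt modification of this pair on which all the $G_{i,w}$ appear, and let $G\le B$ be their sum. We use \cite[Theorem 1.1]{Bir12} (see also \cite[Theorem 1.6]{HX13}): if an lc pair has relatively $\bQ$-trivial log canonical class, then removing an effective $\bQ$-Cartier part of its boundary gives a pair with a Mori fiber space or a good minimal model. As $\cY\to X\times\bA^r$ is birational, $(\cY,B-G)$ has a good minimal model over $X\times\bA^r$.

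Since $K_\cY+B-G\sim_\bQ-G$, the algebra $\bigoplus_{p\ge0}H^0(\cY,\cO_\cY(-pG))$ is finitely generated, and its Proj is a birational contraction $\cZ$ of $\cY$. The pushforward of $B$ makes $\cZ$ an lc pair, crepant to $(\cY,B)$.

The function $\tau$ vanishes to order one along each $G_{i,w}$, so we may regard it as an element of degree one. The affine open set $\cX=D_+(\tau)\subseteq\cZ$ has coordinate ring
\[
\{F\in R[t^{\pm1}]\mid\ord_{G_{i,w}}(F)\ge0\text{ for all }i,w\}=\bigoplus_mR_mt^{-m}.
\]
Thus this ring is normal and finitely generated. The same description shows that every component of $H$ is one of the $G_{i,w}$. So the boundary on $\cX$ is $\Delta_\cX+\Gamma_\cX+H$, where $\Gamma_\cX$ is the closure of $\Gamma\times\bG_m^r$.

As $A_{X,\Delta}=\alpha_i$ on $\Sigma_i$, the divisor $K_\cX+\Delta_\cX+H-\sum\alpha_iH_i$ is the pullback of $K_{X\times\bA^r}+\Delta\times\bA^r+\dv(\tau)$. Therefore $K_\cX+\Delta_\cX+H$ is $\bQ$-Cartier, and $(\cX,\Delta_\cX+H)$ is lc. Finally $R_{e_1}=\fm$ and $R_{e_i}\subseteq\fm$ for all $i$.
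\end{proof}

\subsection{The canonical filtration}
Suppose $d>0$. We call $z_0,\dots,z_q\in\fm\setminus I$ an \emph{adapted list} if their initial forms generate $\gr_u\cO_{W,x}$ and $z_0$ has the initial form $\bar g$ of Lemma \ref{l-perturb}(2). We then put $\Gamma=\frac1\ell\dv(z_0)$. By Theorem \ref{t-theta}(2), the pair $(X,\Delta+\Gamma)$ is lc. In the notation of Lemma \ref{l-perturb}, we have
\begin{equation}\label{e-beta0}
\beta'_0=\ell\cdot a(\beta')\qquad\text{for all }\beta'\in V,
\end{equation}
since this holds at $\beta$. When $d=0$, the list is empty, $V=0$ and $\Gamma=0$.

\begin{thm}\label{t-main}
Fix an adapted list. There is a multiple degeneration $\cX$, obtained from Proposition \ref{p-rees} for this $\Gamma$, with the following property. For every $c\gg0$ there is $\xi_c\in\bR^r_{>0}$ such that $\cF_{\xi_c}=u_c$ and \eqref{e-crit} holds. Moreover $z_j\in R_{m_j}$ for some $m_j$ with $\langle m_j,\xi_c\rangle=\beta_j$.
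\end{thm}

\begin{proof}
\emph{Step 1: the polyhedra.} For $b=(\beta',c)\in V\times\bR$, let
\[
P(b)=\{w\in\LC(X,\Delta+\Gamma)\mid w(z_j)\ge\beta'_j\text{ for all }j,\ w(I)\ge c,\ A_{X,\Delta}(w)=a(\beta')\}.
\]
The condition on $I$ is vacuous if $I=0$. For $c>0$ with $c\ge\beta_j$ for all $j$, we claim that $P(\beta,c)$ is the set of valuations in \eqref{e-uc}.

The ideal $\{u\ge\lambda\}\subseteq R$ is generated by $I$ and the monomials in the $z_j$ of weight at least $\lambda$. So $w\ge\min\{u,c\}$ holds if and only if $w(z_j)\ge\beta_j$ for all $j$ and $w(I)\ge c$. For such $w$, log canonicity and \eqref{e-beta0} give
\[
A_{X,\Delta}(w)\ge w(\Gamma)\ge a(\beta)=A(u).
\]
Thus $A_{X,\Delta}(w)\le A(u)$ forces equality throughout, and the claim follows.

Fix a log resolution of $(X,\Delta)$, $I$ and the $z_j$. On each cone $\sigma\cong\bR^e_{\ge0}$ of $\LC(X,\Delta+\Gamma)$, the functions $w(z_j)$, $w(I)$ and $A_{X,\Delta}(w)$ are rational linear. So $P(b)\cap\sigma$ is a polyhedron. For $f\in R$, the function $w\mapsto w(f)$ on $\sigma$ is a minimum of nonnegative linear forms. Hence
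\begin{equation}\label{e-concave}
\Big(\sum s_iw_i\Big)(f)\ge\sum s_i\,w_i(f)\qquad(s_i\ge0,\ w_i\in\sigma).
\end{equation}
In particular, the infimum of $w(f)$ over a nonempty $P(b)\cap\sigma$ is attained at a vertex.

\emph{Step 2: a chamber.} A vertex of $P(b)\cap\sigma$ is found by turning $e$ independent constraints into equations. So it has the form $y(b)$, where $y\colon V\times\bR\to\bR^e$ is one of finitely many rational linear maps. The condition $y(b)\in P(b)\cap\sigma$ is a finite system of weak rational linear inequalities in $b$.

Collect the nonzero linear forms that occur, for all $\sigma$ and $y$. None vanishes identically on the line $\{\beta\}\times\bR$, as $V$ is the rational envelope of $\beta$. So for some large rational $c_0>0$, they have constant nonzero signs on $\{\beta\}\times[c_0,\infty)$. Let $C$ be the open cone where they have these signs. Its closure contains $(0,1)$. By construction, if $y(b)\in P(b)\cap\sigma$ for one $b\in C$, then this holds for every $b\in\overline C$.

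Let $r=\dim V+1$. Choose a rational basis $\beta^1,\dots,\beta^{r-1}$ of $V$, close to $\beta$, of which $\beta$ is a positive combination. Set
\[
b_i=(\beta^i,c_0)\in C\quad(i<r),\qquad b_r=(0,1)\in\overline C.
\]
Replace each $b_i$ by a multiple so that $b_i$ and the vertices of all $P(b_i)\cap\sigma$ are integral. We keep the notation $b_i=(\beta^i,c_i)$, with $\beta^r=0$, and rescale $u^{\beta^i}$ accordingly. For $c\gg0$ we can write
\[
(\beta,c)=\sum_{i=1}^r\xi_ib_i\qquad\text{with }\xi=\xi_c\in\bR^r_{>0}.
\]

\emph{Step 3: the family.} For $i<r$, apply Lemma \ref{l-approx} to $u^{\beta^i}$. By \eqref{e-AW} and \eqref{e-beta0}, the resulting valuations $w_p$ lie in $P(b_i)$ for $p\gg0$. The set $P(b_r)$ contains an lc place $w_W$ of $(X,\Delta)$ with center $W$. So every $P(b_i)$ is nonempty.

Let $\Sigma_i$ be the set of vertices of the polyhedra $P(b_i)\cap\sigma$. The $z_j$ and $I$ generate $\fm$, so $\Sigma_1\subseteq\Val_{X,x}$. Proposition \ref{p-rees} gives a multiple degeneration with
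\[
R_m=\{f\in R\mid w(f)\ge m_i\text{ for all }i\text{ and all }w\in P(b_i)\}
\]
and $A(\xi)=\sum\xi_i\,a(\beta^i)=A(u)$. By the definition of $P(b_i)$, we have $z_j\in R_{m_j}$ for $m_j=(\beta^1_j,\dots,\beta^r_j)$, and $I\subseteq R_{(c_1,\dots,c_r)}$. Therefore
\begin{equation}\label{e-lower}
\cF_\xi(z_j)\ge\langle m_j,\xi\rangle=\beta_j,\qquad I\subseteq\cF_\xi^c.
\end{equation}

\emph{Step 4: $\cF_\xi=u_c$.} Let $w=y(\beta,c)$ be a vertex of $P(\beta,c)\cap\sigma$. By Step 2, $w=\sum\xi_i\,y(b_i)$ with $y(b_i)\in P(b_i)\cap\sigma$. By \eqref{e-concave}, $w(f)\ge\langle m,\xi\rangle$ for $f\in R_m$. So $u_c\ge\cF_\xi$ by Step 1.

Conversely, write $\cF_\xi=\min_\eta w_\eta$ as in Lemma \ref{l-multi}(2). Each $w_\eta$ has log discrepancy $A(u)$, and $w_\eta\ge\min\{u,c\}$ by \eqref{e-lower}. So each $w_\eta$ occurs in \eqref{e-uc}, and $u_c\le\cF_\xi$.

\emph{Step 5: $\cF_\xi|_W=u$.} This is trivial if $d=0$. Otherwise, $\cF_\xi|_W\ge u$ by \eqref{e-lower}. Let $f\in R_m\setminus I$. Then $m_r\le w_W(f)=0$. For $i<r$, the valuations $w_p$ of Step 3 show that $u^{\beta^i}(f)\ge m_i$. By Lemma \ref{l-perturb}, $u=\sum_{i<r}\xi_iu^{\beta^i}$ in a cone of monomial valuations over $W$. As in \eqref{e-concave}, we get
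\[
u(f)\ge\sum_{i<r}\xi_im_i\ge\langle m,\xi\rangle.
\]
Hence $\cF_\xi|_W\le u$.
\end{proof}

We can now deduce the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{t-fg}]
The existence and uniqueness of $u$ are clear when $d=0$, and follow from Theorem \ref{t-theta}(3)--(4) otherwise. By Theorem \ref{t-main} and Lemma \ref{l-multi}(2), $\gr_{u_c}R\cong\cO(X_0)$ for all $c\gg0$, where $X_0$ is the central fiber of one fixed multiple degeneration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-sd}]
Part (1) follows from Theorem \ref{t-main}, Proposition \ref{p-crit} and Lemma \ref{l-multi}(4). Part (2) is contained in Proposition \ref{p-crit}.

For (3), let $(\cX',\xi')$ be a stable degeneration over $\bA^{r'}$, rescaled so that \eqref{e-crit} holds. Denote its data by $R'_m$, $\Sigma'_i$ and $\alpha'$. After a base change to a simplicial cone in the rational envelope of $\xi'$, we may assume that the entries of $\xi'$ are $\bQ$-linearly independent. Then every nonzero homogeneous element of $\gr_u\cO_{W,x}$, of degree $\lambda$ say, lifts to $R'_m$ for the unique $m$ with $\langle m,\xi'\rangle=\lambda$. So we can choose an adapted list with $z_j\in R'_{m'_j}$ and $\langle m'_j,\xi'\rangle=\beta_j$.

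If $d>0$, then $\beta_0=\ell A(u)=\langle\ell\alpha',\xi'\rangle$, so $m'_0=\ell\alpha'$. If $d=0$, then $\alpha'=0$. In both cases $w(\Gamma)\ge\alpha'_i=A_{X,\Delta}(w)$ for $w\in\Sigma'_i$. Thus $\Sigma'_i\subseteq\LC(X,\Delta+\Gamma)$.

Let $\cX$ be given by Theorem \ref{t-main} for this list. Apply Proposition \ref{p-rees} to all the sets $\Sigma_i$ and $\Sigma'_i$ together. We obtain $\cX''\to\bA^r\times\bA^{r'}$ with $R''_{(m,m')}=R_m\cap R'_{m'}$. It restricts to $\cX\times\bG_m^{r'}$ over $\bA^r\times\bG_m^{r'}$, and to $\bG_m^r\times\cX'$ over $\bG_m^r\times\bA^{r'}$. Hence its restrictions to $\{0\}\times\bA^{r'}$ and $\bA^r\times\{0\}$ are equivariant locally stable degenerations of $(X_0,\Delta_0)$ and $(X'_0,\Delta'_0)$ to the same cone.

Put $\xi''=\frac12(\xi_c,\xi')$, so that $A(\xi'')=A(u)$. Any $f\in R_m\cap R'_{m'}$ satisfies both $u(f)\ge\langle m,\xi_c\rangle$ and $u(f)\ge\langle m',\xi'\rangle$, so $\cF_{\xi''}|_W\le u$. Equality holds because $z_j\in R_{m_j}\cap R'_{m'_j}$. By Proposition \ref{p-crit}, $(\cX'',\xi'')$ is stable.
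\end{proof}

\begin{proof}[Proof of Theorem \ref{t-center} and Corollary \ref{c-alg}]
The theorem is part of Theorem \ref{t-theta}. The corollary follows from it and Theorem \ref{t-klt}(1) when $d>0$, and $\nu(x,X,\Delta)=1$ when $d=0$.
\end{proof}

We end with two examples showing how the lc case differs from the klt case.

\begin{expl}\label{x-cusp}
Let $X=(y_1y_2y_3+y_1^4+y_2^4+y_3^4=0)$ be a cusp, so $d=0$. The $\fm$-adic order is the minimum of three lc places, one for each component of the tangent cone. Every valuation in \eqref{e-uc} is at least $c\cdot\ord_\fm$. Hence $u_c=c\cdot\ord_\fm$, and $X_0=(y_1y_2y_3=0)$ is reducible.
\end{expl}

\begin{expl}\label{x-toric}
Consider the origin in $(\bA^2,(y_1y_2=0))$. Since $d=0$, every degeneration is stable and has $A(\xi)=0$. By Lemma \ref{l-multi}(2), $\cF_\xi$ is a minimum of lc places, that is, of monomial valuations. It is therefore given by a concave piecewise linear function on the quadrant of exponents. The central fiber is the chain $Z_\Pi$ of affine toric surfaces attached to the subdivision $\Pi$ into cones of linearity.

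Every rational subdivision occurs, by Proposition \ref{p-rees} with $r=1$. If $\Pi'$ refines $\Pi$, the case $r=2$ degenerates $Z_\Pi$ equivariantly to $Z_{\Pi'}$. So every stable degeneration degenerates further to a K-semistable cone with more components. In this sense none of them is K-polystable.
\end{expl}

\end{document}
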